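\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\capa}{\operatorname{cap}}

\title[Level sets of gradient interface models]{Percolation of both signs and sharpness for level sets of gradient interface models}
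\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a transient graph of bounded degree, and let $U$ be an even potential whose second derivative is bounded away from $0$ and $\infty$. Consider the Ginzburg--Landau $\nabla\varphi$ model on $G$ with potential $U$. We prove that $\{\varphi\ge\delta\}$ and $\{\varphi\le-\delta\}$ both percolate, for some $\delta>0$ depending only on the maximal degree and on the bounds for $U''$. On $\Z^d$ with $d\ge3$ we also prove that connection probabilities in $\{\varphi\geq h\}$ decay stretched exponentially at every level $h$ above the percolation threshold $h_*$. In particular, $0<h_*=h_{**}<\infty$.
\end{abstract}

\maketitle

\section{Introduction and main results}

For the Gaussian free field $\varphi$ on $\Z^d$ with $d\ge3$, Bricmont, Lebowitz and Maes \cite{BLM87} showed that the level set $\{\varphi\ge h\}$ has an infinite cluster for every $h<0$. The critical level $h_*$ is therefore nonnegative. Rodriguez and Sznitman \cite{RS13} showed that $h_*$ is finite, and that connection probabilities decay quickly above a second finite level $h_{**}\ge h_*$. This left two basic questions. Is $h_*>0$ for all $d\geq 3$, so that both signs percolate? Is $h_*=h_{**}$?

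Drewitz, Pr\'evost and Rodriguez \cite{DPR18} answered the first question by means of Lupu's coupling with random interlacements \cite{Lup16}. Positivity is also known on graphs with regular polynomial volume growth and Green function decay \cite{DPR18b}, and on several classes of trees \cite{AS18,DGP24}. Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS23} answered the second question by writing the field as a sum of independent finite-range fields. Muirhead \cite{Mui24} proved subcritical sharpness for a large class of Gaussian fields that admit such a decomposition.

Much less is known when the quadratic interaction is replaced by a uniformly convex one, which gives the Ginzburg--Landau $\nabla\varphi$ model. The argument of \cite{BLM87} still gives $h_*\ge0$, and Rodriguez \cite{Rod16} proved decoupling inequalities which give a nonpercolative phase with fast decay at high levels. But the coupling and the decomposition just mentioned are Gaussian tools. To our knowledge both questions have remained open for this model, and the first has remained open even for the free field on a general transient graph of bounded degree. In this paper we answer both.

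Fix $L\ge1$ and an even function $U\in C^2(\R)$ with
\begin{equation}\label{eq:U}
1\le U''\le L.
\end{equation}
Any even potential with $U''$ bounded away from $0$ and $\infty$ takes this form after rescaling the field. Let $G=(V,E)$ be an infinite connected graph with degrees at most $\Delta$. For finite $\Lambda\subset V$, let $P_\Lambda$ be the law of the field that vanishes outside $\Lambda$ and has density on $\R^\Lambda$ proportional to
\[
\exp\Big[-\sum_{xy\in E:\ \{x,y\}\cap\Lambda\ne\emptyset}U(\varphi_x-\varphi_y)\Big].
\]
The choice $U(s)=s^2/2$ gives the Gaussian free field. The law $P_\Lambda$ is invariant under $\varphi\mapsto-\varphi$. By the Brascamp--Lieb inequality \cite{BL76}, the variance of a linear function of $\varphi$ is at most its value for the free field. Hence, if $G$ is transient, $P_\Lambda$ has weak limit points as $\Lambda\uparrow V$. We write $\capa(o)>0$ for the effective conductance between a vertex $o$ and infinity, all edges having unit conductance. Our first result is

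\begin{theorem}\label{thm:signs}
There exists $\delta=\delta(\Delta,L)>0$ with the following property. If $G$ is transient and $P$ is any limit point of $P_\Lambda$, then for every $o\in V$,
\[
P\big(o\leftrightarrow\infty\text{ in }\{\varphi\ge\delta\}\big)=P\big(o\leftrightarrow\infty\text{ in }\{\varphi\le-\delta\}\big)\ge\tfrac14\big(1-e^{-2\delta^2\capa(o)}\big)>0 .
\]
\end{theorem}

On $\Z^d$ with $d\ge3$, the measures $P_\Lambda$ converge to a translation invariant and ergodic measure $P$; a proof is included in the Appendix. Write $|x|$ for the $\ell^\infty$ norm, $B_n(x):=\{y:|y-x|\le n\}$, $B_n:=B_n(0)$ and $\partial B_n:=\{y:|y|=n\}$. Set $\theta_0:=1$ and, for $n\geq1$,
\[
\theta_n(h):=P\big(0\leftrightarrow\partial B_n\text{ in }\{\varphi\ge h\}\big),\qquad
h_*:=\inf\big\{h:\lim_{n\to\infty}\theta_n(h)=0\big\}.
\]
Our second result is

\begin{theorem}\label{thm:sharp}
Consider the $\nabla\varphi$ model on $\Z^d$, $d\ge3$, with a potential satisfying \eqref{eq:U}. Then $0<h_*<\infty$, and the following hold.
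\begin{enumerate}
\item[(i)] If $|h|<h_*$, then $P$ almost surely each of $\{\varphi\ge h\}$ and $\{\varphi\le h\}$ has exactly one infinite cluster.
\item[(ii)] There is $\gamma=\gamma(d)>0$ such that for every $h>h_*$ there is $c>0$ with $\theta_n(h)\le\exp(-cn^\gamma)$ for all $n\ge1$.
\end{enumerate}
\end{theorem}

\begin{remark}
Let $h_{**}:=\inf\{h:\inf_nP(B_n\leftrightarrow\partial B_{2n}\text{ in }\{\varphi\ge h\})=0\}$. Part (ii) and a union bound give $h_{**}=h_*$.
\end{remark}

\begin{remark}
Theorem \ref{thm:signs} comes from a crossing estimate on finite graphs, Proposition \ref{prop:network} below, which does not need transience. For example, it shows that in a box of $\Z^2$ with zero boundary values, $\{\varphi\ge\delta\}$ crosses the box with probability bounded below uniformly in its size.
\end{remark}

\begin{remark}
For the free field, \cite{DGRS23} also proves local uniqueness of large clusters at every $h<h_*$. We do not prove that supercritical statement for general $U$, and we say nothing about the level $h_*$ itself.
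\end{remark}

Our starting point is the work of Jiang and Lang \cite{JL25} on percolation of both signs in a three-dimensional Ising model. They use a symmetry to find a submodel that is at least critical, and link it to the full model through an extra parameter $p$. Their main estimate says that the total influence of the dependent field is at most a constant times the expected number of pivotal sites, uniformly in the volume. To prove it, they dominate the effect of one spin by a small deterministic field. We follow this plan, but its implementation in \cite{JL25} relies on exponential mixing and on uniform finite energy, and a massless unbounded field has neither.

For Theorem \ref{thm:signs}, the model that is at least critical is a bond percolation obtained from the reflection $\varphi\mapsto 2h-\varphi$, and the parameter $p$ opens additional edges. The difficulty is that the field might be very large, or very close to $h$, precisely at the pivotal edges. The main new step (Lemma \ref{lem:upper}) excludes large values. We explore a cluster and stop when the conditional mean at a given vertex first becomes large. From that moment the vertex joins the cluster with probability at least $2/3$, so large values cannot carry most of the pivotal probability. For Theorem \ref{thm:sharp}, we write the field as a function of the noise in its Langevin dynamics. A perturbation of the noise is dominated by a small deterministic shift of the field (Proposition \ref{prop:noise}), and this turns influences into pivotal probabilities.

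Several ingredients have a longer history. Strict inequalities through an extra parameter go back to Aizenman and Grimmett \cite{AG91}. The reflection clusters appear in \cite{She05,CP20}, and for the free field they are the clusters of \cite{Lup16}. Inequality \eqref{eq:BLM} is the argument of \cite{BLM87}. The use of the OSSS inequality \cite{OSSS05} to prove sharpness is due to Duminil-Copin, Raoufi and Tassion \cite{DRT19}, and its combination with Gaussian isoperimetry for strongly correlated fields follows \cite{Mui24}. Coupling by the Langevin dynamics and heat kernel bounds for its linearization come from \cite{FS97,NS97,GOS01}.

Section \ref{sec:com} collects comparison inequalities. Section \ref{sec:diff1} compares the derivatives in $h$ and in $p$. Section \ref{sec:diff2} proves a differential inequality for $\theta_n$. Section \ref{sec:pf} deduces the two theorems, and the Appendix constructs the infinite-volume measure on $\Z^d$.

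\section{Some comparison and correlation inequalities}\label{sec:com}

For $a,b\ge0$ put $J(a,b):=U(a+b)-U(a-b)$. This function is symmetric and equals $\int_0^b\int_{-a}^aU''(s+t)\,ds\,dt$, so
\begin{equation}\label{eq:J}
2ab\le J(a,b)\le 2Lab .
\end{equation}
We use Pr\'ekopa's theorem (marginals of log-concave functions are log-concave; see \cite{BL76}) without further reference.

Let $D$ be a finite graph and let $W_z:\R\to\R$, $z\in D$, be convex. We first consider probability measures on $\R^D$ with density proportional to
\begin{equation}\label{eq:nu}
\exp\Big[-\sum_{zz'\text{ edge of }D}U(a_z-a_{z'})-\sum_{z\in D}W_z(a_z)\Big].
\end{equation}
Since $U$ is convex, they satisfy the FKG inequality \cite{Pre74}. Let $f_z$ denote the density of $a_z$.

\begin{proposition}\label{prop:basic}
Under \eqref{eq:nu} the following hold for all $x,z\in D$.
\begin{enumerate}
\item[(i)] Let $c\in\R$. If $W_v(c+s)\le W_v(c-s)$ for all $v\in D$ and $s\ge0$, then $f_z(c+s)\ge f_z(c-s)$ for all $s\ge0$. The same holds with both inequalities reversed.
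\item[(ii)] We have $-\log f_z=W_z+\Xi$, where $0\le\Xi''\le L\deg_D(z)$.
\item[(iii)] The law of $a$ given $a_z=s$ is stochastically nondecreasing in $s$, and $s\mapsto\EE[a_x\mid a_z=s]$ is $1$-Lipschitz.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Condition on $\rho_v:=|a_v-c|$ for all $v$. The signs of $a_v-c$ form an Ising model with couplings $J(\rho_v,\rho_{v'})/2\ge0$ and fields $(W_v(c-\rho_v)-W_v(c+\rho_v))/2\ge0$. By Griffiths' inequality \cite{KS68}, each sign has nonnegative mean. The reversed statement follows by symmetry.

(ii) The function $\Xi$ is convex by Pr\'ekopa's theorem. Differentiating under the integral shows that $\Xi''(s)$ is the conditional mean of $\sum_{z'\sim z}U''(s-a_{z'})$ minus a variance.

(iii) Let $s<s'$. The function $U(\cdot-s)-U(\cdot-s')$ is nondecreasing, so FKG gives the first claim. Given $a_z=s$, the field $a-s$ has single-site potentials $W_v(\cdot+s)$, and $W_v(\cdot+s')-W_v(\cdot+s)$ is nondecreasing. So $a-s$ is stochastically nonincreasing in $s$, which gives the second claim.
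\end{proof}

A \emph{network} is a finite graph whose vertex set is a disjoint union $\Lambda\cup X\cup Y$, such that every edge meets $\Lambda$ and every component of $\Lambda$ is adjacent to $X\cup Y$. The sets $X$ and $Y$ are nonempty and their vertices are called \emph{terminals}. The field on a network has law $P_\Lambda$, so it vanishes at the terminals. Let $C(X,Y)$ be the effective conductance between $X$ and $Y$.

The next proposition provides the model that is at least critical. For the free field it holds with equality \cite{LW18}.

\begin{proposition}\label{prop:critical}
On a network, let $\delta>0$ and $a:=\varphi+\delta$. Given $\varphi$, open each edge $uv$ independently with probability $1-\exp[-J(a_u^+,a_v^+)]$. Then
\[
\PP(X\leftrightarrow Y)\ge1-e^{-2\delta^2C(X,Y)} .
\]
\end{proposition}

\begin{proof}
Open also each edge with two negative endpoints, with probability $1-\exp[-J(|a_u|,|a_v|)]$. This does not affect the event $\{X\leftrightarrow Y\}$. The joint weight of the field and the edges is then
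\[
\prod_{uv}e^{-U(|a_u|+|a_v|)}\prod_{uv\text{ open}}\big(e^{J(|a_u|,|a_v|)}-1\big)I_{\{a_ua_v>0\}} .
\]
Let $Z(s)$ be the partition function with $a=s$ on $X$ and $a=\delta$ on $Y$. Changing the sign of $a$ on the cluster of $X$ preserves weights. It maps the configurations counted by $Z(\delta)$ in which $X\nleftrightarrow Y$ bijectively onto those counted by $Z(-\delta)$. Hence $\PP(X\nleftrightarrow Y)=Z(-\delta)/Z(\delta)$.

By \eqref{eq:U} and Dirichlet's principle, the Hamiltonian minus $\frac12C(X,Y)(s-\delta)^2$ is jointly convex in $s$ and $(a_v)_{v\in\Lambda}$. So $-\log Z(s)-\frac12C(X,Y)(s-\delta)^2$ is convex. It is also symmetric about $s=\delta$, hence minimal there. Evaluating it at $s=-\delta$ finishes the proof.
\end{proof}

We turn to the dynamics. Let $\Lambda\subset\Z^d$ be finite, $d\ge3$, and let $(\beta_x)_{x\in\Z^d}$ be independent two-sided Brownian motions. Consider
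\begin{equation}\label{eq:langevin}
d\varphi_x(t)=-\sum_{y\sim x}U'(\varphi_x(t)-\varphi_y(t))\,dt+\sqrt2\,d\beta_x(t)\quad(x\in\Lambda),\qquad \varphi=0\text{ outside }\Lambda .
\end{equation}
The drift is minus the gradient of a uniformly convex function. So the solution started from $0$ at time $-S$ converges, as $S\to\infty$, to a stationary process $\varphi^\Lambda(t)$ whose law at a fixed time is $P_\Lambda$. Since the noise is additive, this construction makes sense for every continuous noise of at most polynomial growth.

Suppose that $\beta$ is replaced by $\beta+w$. The resulting change $u$ of the solution vanishes outside $\Lambda$, and in $\Lambda$ it satisfies
\begin{equation}\label{eq:linear}
du=\cL_tu\,dt+\sqrt2\,dw,\qquad(\cL_tu)_x:=\sum_{y\sim x}c_{xy}(t)(u_y-u_x),
\end{equation}
for some coefficients $c_{xy}(t)=c_{yx}(t)\in[1,L]$. The coefficients depend on $\beta$ and $w$, but the following bounds do not. The norm $\|\dot w\|$ is that of $L^2(\Lambda\times\R)$.

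\begin{proposition}\label{prop:noise}
There is $C=C(d)$ such that the following hold for all $T\ge1$ and $x\in\Lambda$.
\begin{enumerate}
\item[(i)] If $\dot w$ is supported in the times $t\le-T$, then $|u_x(0)|\le CT^{-1/4}\|\dot w\|$.
\item[(ii)] If $\dot w$ is supported in $\{y\}\times[-T,0]$, then $|u_x(0)|\le\kappa_y(x)\|\dot w\|$, where
\[
\kappa_y(x):=\sqrt{2T}\,\min\{1,e^{4dLT-|x-y|}\}.
\]
\item[(iii)] Let $\rho\geq1$ be an integer. If $w$ vanishes at all times $t\le-T$ and at all sites of $B_\rho(x)$, and $|w|\le r$, then $|u_x(0)|\le6dLrT\,e^{4dLT-\rho}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $q_t(x,\cdot)$ be the distribution at time $t$ of the walk started at $x$, with jump rates $c(-s)$ at time $s$, killed outside $\Lambda$. Its number of jumps is dominated by a Poisson variable of mean $2dLt$, so
\begin{equation}\label{eq:speed}
\sum_{y:\,|y-x|\ge\rho}q_t(x,y)\le e^{4dLt-\rho}.
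\end{equation}
Let $n(t):=\sum_yq_t(x,y)^2$. The rates are symmetric and at least $1$, and $\sum_yq_t(x,y)\le1$. Nash's inequality on $\Z^d$ therefore gives $n'\le-c\,n^{1+2/d}$, so $n(t)\le Ct^{-d/2}$.

In cases (i) and (ii), Duhamel's formula reads
\[
u_x(0)=\sqrt2\int_0^\infty\sum_yq_t(x,y)\,\dot w_y(-t)\,dt .
\]
Cauchy--Schwarz and $\int_T^\infty n(t)\,dt\le CT^{-1/2}$ give (i). Cauchy--Schwarz and \eqref{eq:speed} give (ii).

In case (iii), the function $v:=u-\sqrt2w$ vanishes at time $-T$ and solves $\partial_tv=\cL_tv+\sqrt2\cL_tw$. The function $\cL_tw$ vanishes on $B_{\rho-1}(x)$ and is bounded by $4dLr$. Since $u_x(0)=v_x(0)$, Duhamel's formula and \eqref{eq:speed} give the claim.
\end{proof}

\section{A differential inequality in two parameters}\label{sec:diff1}

In this section we fix a network in which every vertex of $\Lambda$ has degree at most $\Delta$. All constants depend only on $\Delta$ and $L$.

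Let $h\in[-1,1]$ and $p\in[0,1/2]$. Put $a:=\varphi-h$ and $\psi(s):=1-e^{-s}$. Define $b_v:=a_v^+$ for $v\in\Lambda$, and $b_v:=1$ for a terminal $v$. For an edge $uv$ with $v\in\Lambda$, set
\begin{equation}\label{eq:Je}
J_{uv}:=p\,\psi(b_u)\psi(b_v)+\begin{cases}J(b_u,b_v),&u\in\Lambda,\\ 2Lb_v,&u\in X\cup Y.\end{cases}
\end{equation}
By \eqref{eq:J},
\begin{equation}\label{eq:Jebounds}
2b_ub_v\le J_{uv}\le(2L+1)b_ub_v .
\end{equation}
Given $\varphi$, open each edge $e$ independently with probability $1-e^{-J_e}$. Let $\mu_{p,h}$ be the joint law of the field and the edges. When the parameters are fixed we write $\PP$ and $\EE$ for this law and its expectation. Note that $\varphi>h$ at every vertex of $\Lambda$ that lies on an open edge.

\begin{proposition}\label{prop:diff}
There is $\Gamma=\Gamma(\Delta,L)<\infty$ such that the event $\cH:=\{X\leftrightarrow Y\}$ satisfies
\[
-\frac{\partial\mu_{p,h}(\cH)}{\partial h}\le\Gamma\,\frac{\partial\mu_{p,h}(\cH)}{\partial p}\qquad\text{on }[0,1/2]\times[-1,1].
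\]
\end{proposition}

Let $\cC_X$ and $\cC_Y$ be the sets of vertices connected to $X$ and to $Y$. For an ordered pair $(x,y)$ of neighbors, define
\[
\cP_{xy}:=\cH^c\cap\{x\in\cC_X,\ y\in\cC_Y\},\qquad N:=\sum_{(x,y)}\PP(\cP_{xy}).
\]
Thus $N$ is the expected number of closed pivotal edges. We start by expressing the two derivatives through these events.

\begin{lemma}\label{lem:derivative}
The function $\mu_{p,h}(\cH)$ is continuously differentiable, and
\begin{align*}
\frac{\partial\mu_{p,h}(\cH)}{\partial p}&=\sum_{(x,y)}\EE[\psi(b_x)\psi(b_y);\cP_{xy}],\\
-\frac{\partial\mu_{p,h}(\cH)}{\partial h}&\le(2L+1)\sum_{(x,y)}\EE[b_x+b_y;\cP_{xy}].
\end{align*}
\end{lemma}

\begin{proof}
The law of $\varphi$ does not depend on $(p,h)$. The function $(p,h)\mapsto\mu_{p,h}(\cH\mid\varphi)$ is Lipschitz with an integrable constant. It is continuously differentiable except where $h=\varphi_v$ for some $v\in\Lambda$, which for a fixed $h$ has probability zero. So we may differentiate under the expectation.

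By Russo's formula, the derivative of $\mu_{p,h}(\cH\mid\varphi)$ with respect to $J_{xy}$ is $\PP(\cP_{xy}\cup\cP_{yx}\mid\varphi)$. This gives the first identity. On $\cP_{xy}$ we have $b_x,b_y>0$. If $x,y\in\Lambda$, then
\[
-\partial_hJ_{xy}\le2U'(b_x+b_y)+p(b_x+b_y)\le(2L+1)(b_x+b_y).
\]
If one endpoint is a terminal, then $-\partial_hJ_{xy}\le2L+1$ and $b_x+b_y\ge1$.
\end{proof}

It remains to show that, under the pivotal events, $b_x$ and $b_y$ are typically neither large nor small. Both statements will follow by exploring clusters.

An \emph{exploration} maintains a set $R$ of revealed vertices, starting from $R=X\cup Y$. At each step it selects, as a function of the past, an unexamined edge $uz$ with $u\in R$, and reveals whether this edge is open. If it is open and $z\notin R$, then $z$ is added to $R$ and $a_z$ is revealed. In particular $a_u>0$ for all $u\in R\cap\Lambda$.

At any stage, let $D:=\Lambda\setminus R$, and let $F$ be the set of edges between $R$ and $D$ that have been found closed. Each edge $e\in F$ contributes a factor $e^{-J_e}$ to the conditional density. So the conditional law of $(a_z)_{z\in D}$ has the form \eqref{eq:nu}, with $W_z=\sum_{u\in R,\,u\sim z}w_{uz}$ and
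\begin{equation}\label{eq:w}
w_{uz}(s)=\begin{cases}
U(s-a_u),&uz\notin F,\\
U(a_u+|s|)+p\,\psi(a_u)\psi(s^+),&uz\in F,\ u\in\Lambda,\\
U(s+h)+2Ls^++p\,\psi(1)\psi(s^+),&uz\in F,\ u\in X\cup Y.
\end{cases}
\end{equation}
The convexity of these functions is checked in the next proof. Put $M:=L+2$.

\begin{lemma}\label{lem:conditional}
At any stage of an exploration, let $z\in D$ have a neighbor in $R$, and let $V_z:=-\log f_z$, where $f_z$ is the conditional density of $a_z$.
\begin{enumerate}
\item[(i)] The function $V_z(s)-s^2/4$ is convex. The minimizer $s_0$ of $V_z$ satisfies $s_0\ge-M$, and the conditional mean of $(a_z-s_0)^2$ is at most $2$.
\item[(ii)] For $0<s\le1$ we have $V_z'(s)\le\Delta L(M+1)+(2L+1)\sum_{u:\,uz\in F}b_u$.
\item[(iii)] If all edges between $R$ and $D$ belong to $F$, then the conditional mean of $a_z$ is at most $0$. If each of them belongs to $F$ or contains a terminal, then this mean is at most $1$.
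\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=w_{uv}$ be any of the functions in \eqref{eq:w}. Since $p\le1/2$ and $-1\le\psi''\le0$ on $(0,\infty)$, we have $1/2\le w''\le L$ away from $0$. The jump of $w'$ at $0$ is zero if $uv\notin F$, and lies in $[0,(2L+1)b_u]$ if $uv\in F$. So $w(s)-s^2/4$ is convex. By Proposition \ref{prop:basic}(ii), so is $V_z(s)-s^2/4$. Integration by parts gives
\[
1=\int(s-s_0)V_z'(s)f_z(s)\,ds\ge\frac12\int(s-s_0)^2f_z(s)\,ds .
\]

Next we check that
\begin{equation}\label{eq:tilt}
w(-M+s)\le w(-M-s)\qquad\text{for all }s\ge0 .
\end{equation}
If $uv\notin F$ or $s\le M$, this reads $U(s-M-a_u)\le U(s+M+a_u)$, which holds because $M+a_u\ge0$. Now let $uv\in F$ and $s>M$. For $u\in\Lambda$, the right side of \eqref{eq:tilt} minus the left side is at least
\[
J(a_u+s,M)-\tfrac12\ge2M^2-\tfrac12>0 .
\]
For a terminal $u$, it is at least
\[
J(s,M-h)-(2L+1)s\ge\big(2(M-1)-2L-1\big)s>0 .
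\]
This proves \eqref{eq:tilt}. Proposition \ref{prop:basic}(i) now gives $f_z(-M+s)\ge f_z(-M-s)$ for $s\ge0$. Since $s_0$ is the unique maximizer of $f_z$, we get $s_0\ge-M$. This proves (i).

Away from $0$ we have $V_z''\le\Delta L$, and the jump of $V_z'$ at $0$ is at most $(2L+1)\sum_{u:\,uz\in F}b_u$. The left derivative of $V_z$ at $s_0\ge-M$ is nonpositive. This gives (ii).

For (iii), let $uv\in F$. Then $w(s)\ge w(-s)$ for $s\ge0$. This is clear for $u\in\Lambda$, and for a terminal it follows from $|U(s+h)-U(s-h)|\le2Ls$. By convexity, $w$ is then nondecreasing on $[0,\infty)$. Hence
\[
w(c+s)\ge w(|c-s|)\ge w(c-s)\qquad\text{for all }c,s\ge0 .
\]
For an unexamined edge at a terminal, $w(s)=U(s+h)$ satisfies $w(1+s)\ge w(1-s)$. Now apply the reversed form of Proposition \ref{prop:basic}(i) with $c=0$ and with $c=1$.
\end{proof}

For the next two lemmas, we first explore from $Y$ until every edge that meets $\cC_Y$ has been examined, or until $X$ is reached. Let $\cF$ be the resulting $\sigma$-algebra. Fix $x\in\Lambda$. We work on the $\cF$-measurable event that $X\nleftrightarrow Y$, $x\notin\cC_Y$, and $x$ has a neighbor in $\cC_Y$. Write $\PP'$ and $\EE'$ for probability and expectation given $\cF$.

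\begin{lemma}\label{lem:upper}
There is a constant $C_1\geq1$ such that $\EE'[a_x;x\in\cC_X]\le C_1\,\PP'(x\in\cC_X)$.
\end{lemma}

\begin{proof}
Continue by exploring $\cC_X$, one edge $uz$ with $z\notin R$ at a time, until $x$ is revealed or no such edge is left. Let $(\cF_t)$ be the filtration, with $\cF_0=\cF$, and set
\[
m_t:=\EE[a_x\mid\cF_t],\qquad\tau:=\inf\{t:m_t\ge2\}.
\]
By Lemma \ref{lem:conditional}(iii), $m_0\le1$, so $\tau\ge1$. The vertex $x$ has a neighbor in $R$ from the start. So by Lemma \ref{lem:conditional}(i), the variance of $a_x$ given $\cF_t$ is at most $2$ for all $t$.

\emph{Step 1: a large mean forces a connection.} If the exploration ends without revealing $x$, then all edges between $R$ and $D$ are closed, and the final conditional mean of $a_x$ is at most $0$. Hence $\EE[a_x;x\notin\cC_X\mid\cF_\tau]\le0$ on $\{\tau<\infty\}$. By Cauchy--Schwarz,
\begin{equation}\label{eq:BLM}
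m_\tau\le\EE[a_x;x\in\cC_X\mid\cF_\tau]\le\big((m_\tau^2+2)\,\PP(x\in\cC_X\mid\cF_\tau)\big)^{1/2}.
\end{equation}
Since $m_\tau\ge2$, the last probability is at least $2/3$. Therefore
\begin{equation}\label{eq:tau}
\PP'(\tau<\infty)\le\tfrac32\,\PP'(x\in\cC_X).
\end{equation}

\emph{Step 2: the overshoot is bounded.} We claim that, on $\{\tau>t\}$,
\begin{equation}\label{eq:overshoot}
\EE[m_{t+1};m_{t+1}\ge2\mid\cF_t]\le C\,\PP(m_{t+1}\ge2\mid\cF_t).
\end{equation}
Let $uz$ be the edge examined at this step; if there is none, both sides vanish. Let $f$ be the density of $a_z$ given $\cF_t$, and let $s_0$ be its maximizer. Put $g(s):=\EE[a_x\mid\cF_t,a_z=s]$. By Proposition \ref{prop:basic}(iii), $g$ is nondecreasing and $1$-Lipschitz.

If $uz$ is found closed, the conditional density is multiplied by a nonincreasing function of $a_z$. Then $m_{t+1}\le m_t<2$ by FKG. If it is found open and $a_z=s$, then $s>0$ and $m_{t+1}=g(s)$. Let $k(s)$ be the probability that $uz$ is open given $a_z=s$, and let $S:=\{s>0:g(s)\ge2\}$. Then \eqref{eq:overshoot} reads
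\[
\int_Sgfk\le C\int_Sfk .
\]
We may assume that $S$ is nonempty, so that it is a half-line with some left endpoint $s_1\ge0$. Let $s_2:=\max\{s_0,s_1\}$.

Since $m_t=\int gf$, Lemma \ref{lem:conditional}(i) gives $g(s_0)\le m_t+\sqrt2\le4$. If $s_1>0$, then $g(s_1)=2$. If $s_1=0>s_0$, then $g(s_1)\le g(s_0)+M$. In all cases $g(s_2)\le4+M$, so
\begin{equation}\label{eq:g}
g(s)\le4+M+(s-s_2)^+ .
\end{equation}

Let $k_0(s):=1-e^{-2b_us}$. By \eqref{eq:Jebounds}, $k_0\le k\le(L+1)k_0$ on $(0,\infty)$. As $k_0$ is concave and $k_0(s_2)\ge0$, the function $r\mapsto k_0(s_2+r)/r$ is nonincreasing on $(0,\infty)$. As $s_2\ge s_0$, Lemma \ref{lem:conditional}(i) shows that $r\mapsto f(s_2+r)e^{r^2/4}$ is nonincreasing there too. So the law on $(0,\infty)$ with density proportional to $(fk_0)(s_2+r)$ is stochastically dominated by the law with density proportional to $re^{-r^2/4}$. The latter has mean $\sqrt\pi$. Consequently
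\[
\int_{s_2}^\infty(s-s_2)f(s)k(s)\,ds\le(L+1)\sqrt\pi\int_{s_2}^\infty fk_0\le(L+1)\sqrt\pi\int_Sfk .
\]
Together with \eqref{eq:g}, this proves \eqref{eq:overshoot}.

\emph{Step 3: conclusion.} Summing \eqref{eq:overshoot} over $t$ gives $\EE'[m_\tau;\tau<\infty]\le C\,\PP'(\tau<\infty)$. If $\tau=\infty$ and $x\in\cC_X$, then $a_x$ has been revealed and $a_x<2$. If $\tau<\infty$, then $\EE[a_x^+\mid\cF_\tau]\le m_\tau+\sqrt2$. Hence
\[
\EE'[a_x;x\in\cC_X]\le2\,\PP'(x\in\cC_X)+(C+\sqrt2)\,\PP'(\tau<\infty),
\]
and \eqref{eq:tau} finishes the proof.
\end{proof}

Small values are easier to handle, once they are measured against the neighboring values in $\cC_Y$.

\begin{lemma}\label{lem:lower}
Let $Q_x:=\Delta L(M+1)+(2L+1)\sum_{v\in\cC_Y,\,v\sim x}b_v$. For every $\varepsilon>0$,
\[
\PP'(x\in\cC_X,\ a_x\le\varepsilon)\le6\,Q_x\,\varepsilon\,\PP'(x\in\cC_X).
\]
\end{lemma}

\begin{proof}
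We may assume that $\varepsilon\le1/(2Q_x)$. Explore the cluster of $X$ as far as possible without examining any further edge at $x$, and condition on the outcome. The edges of $F$ at $x$ are then exactly those that lead to $\cC_Y$. Let $f$ be the conditional density of $a_x$. By Lemma \ref{lem:conditional}(ii), $f(s')\ge f(s)/e$ whenever $0<s\le s'\le1/Q_x$. Hence
\[
\int_0^\infty f\ge\int_\varepsilon^{1/Q_x}f\ge\frac1{2eQ_x}\cdot\frac1\varepsilon\int_0^\varepsilon f .
\]
Now $x\in\cC_X$ if and only if one of the edges from the explored cluster of $X$ to $x$ is open. Given the field, the probability of this event is a nondecreasing function of $a_x$ that vanishes for $a_x\le0$. Weighting $f$ by such a function can only decrease the ratio $\int_0^\varepsilon f/\int_0^\infty f$. Since $2e\le6$, averaging over the exploration proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:diff}]
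Let $x\in\Lambda$ and $y\sim x$. On the $\cF$-measurable event $\{X\nleftrightarrow Y,\ y\in\cC_Y,\ x\notin\cC_Y\}$, the event $\cP_{xy}$ coincides with $\{x\in\cC_X\}$. So Lemma \ref{lem:upper} gives $\EE[b_x;\cP_{xy}]\le C_1\PP(\cP_{xy})$. This bound is trivial for $x\in X$. Exchanging the roles of $X$ and $Y$ gives the same bound for $b_y$. By Lemma \ref{lem:derivative},
\begin{equation}\label{eq:dh}
-\frac{\partial\mu_{p,h}(\cH)}{\partial h}\le2(2L+1)C_1N .
\end{equation}

If $\cP_{xy}$ occurs and $v\in\cC_Y$ is a neighbor of $x$, then $\cP_{xv}$ occurs. Hence
\[
\sum_{(x,y):\,x\in\Lambda}\EE[Q_x;\cP_{xy}]\le\Delta L(M+1)N+(2L+1)\Delta\sum_{(x,v)}\EE[b_v;\cP_{xv}]\le C_2N
\]
for a constant $C_2\ge1$. Take $\varepsilon:=1/(24C_2)$. Terminals have $b=1>\varepsilon$, so Lemma \ref{lem:lower} gives
\[
\sum_{(x,y)}\PP(\cP_{xy},\ b_x\le\varepsilon)\le N/4 .
\]
By symmetry the same holds with $b_y$ in place of $b_x$. Lemma \ref{lem:derivative} then gives
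\[
\frac{\partial\mu_{p,h}(\cH)}{\partial p}\ge\tfrac12\psi(\varepsilon)^2N .
\]
Comparing this with \eqref{eq:dh} completes the proof.
\end{proof}

\section{A differential inequality for the one-arm probability}\label{sec:diff2}

In this section $G=\Z^d$ with $d\ge3$, and constants depend only on $d$ and $L$. Set $\Sigma_n(h):=\sum_{j=0}^{n-1}\theta_j(h)$ and $\alpha:=1/(16d+8)$. We prove a differential inequality in finite volume, whose integrated form is the following.

\begin{proposition}\label{prop:onearm}
There is $c_0>0$ such that for all $n\ge1$, $h\ge0$ and $\varepsilon>0$,
\[
\theta_n(h+\varepsilon)\le\exp\big[-c_0\,\varepsilon\,\big(n/\Sigma_n(h)\big)^{\alpha}\big].
\]
\end{proposition}

We use two known inequalities.

\emph{The OSSS inequality} \cite{OSSS05,DRT19}. Let $\chi$ be a $\{0,1\}$-valued function of finitely many independent random variables, with values in arbitrary spaces. Suppose that an algorithm determines $\chi$ by querying the variables one at a time. Then $\Var(\chi)\le\sum_i\delta_i\Inf_i$. Here $\delta_i$ is the probability that the $i$th variable is queried, and $\Inf_i$ is the probability that resampling it changes $\chi$.

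\emph{Gaussian isoperimetry} \cite{Bor75}. Let $\nu$ be a Wiener measure, $K$ the unit ball of its Cameron--Martin space, and $\Phi$ the standard normal distribution function. If $A,A'$ are measurable and $A+\varepsilon K\subset A'$, then $\nu(A')\ge\Phi(\Phi^{-1}(\nu(A))+\varepsilon)$. The function $\mathcal I:=\Phi'\circ\Phi^{-1}$ is symmetric about $1/2$. On $[0,1/2]$ it is increasing and satisfies $\mathcal I(q)\ge cq\sqrt{\log(1/q)}$.

We also use a density bound, valid on any graph. Given all other values, the negative log-density of $\varphi_x$ has second derivative at most $\Delta L$. So under $P_\Lambda$,
\begin{equation}\label{eq:density}
\text{the density of $\varphi_x$ is at most $\sqrt{\Delta L}$ for each }x\in\Lambda .
\end{equation}

Fix $n$, $h$ and a finite set $\Lambda\supset B_n$, and let $\varphi:=\varphi^\Lambda(0)$ be given by \eqref{eq:langevin}. Let $A\subset\R^\Lambda$ be the increasing event that $0\leftrightarrow\partial B_n$ in $\{\varphi\ge h\}$, and let $\theta^\Lambda(h):=P_\Lambda(A)$. The function $v\mapsto P_\Lambda(\varphi+v\in A)$ is continuously differentiable on $\R^\Lambda$, as one sees by moving the shift into the density. Let $\pi_x\ge0$ be its partial derivatives at $v=0$. They are the pivotal densities of the sites, and
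\[
\Pi:=\sum_{x\in\Lambda}\pi_x=-\frac{d\theta^\Lambda}{dh}.
\]

We now split the noise into independent variables. Let $T\ge2$ and $r:=T^{d+2}$. Let $O$ be the collection of all increments of $(\beta_y)_{y\in\Lambda}$ before time $-T$; we treat it as a single variable. For $y\in\Lambda$, let $\xi_y$ be the path $(\beta_y(t)-\beta_y(-T))_{-T\le t\le0}$, and call it \emph{large} if $\sup|\xi_y|>r$. This has probability
\[
\lambda\le2e^{-r^2/(2T)}.
\]
We generate $\xi_y$ from two independent variables $Z_y$ and $S_y$. With probability $\lambda$, the variable $Z_y$ is a Brownian path conditioned to be large, and otherwise it is empty. The variable $S_y$ is a Brownian path conditioned not to be large. We set $\xi_y:=Z_y$ if $Z_y$ is nonempty, and $\xi_y:=S_y$ otherwise. Then $\chi:=I_A(\varphi)$ is a function of the independent variables $O$, $(Z_y)_{y\in\Lambda}$ and $(S_y)_{y\in\Lambda}$.

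\begin{lemma}\label{lem:influence}
The influences of these variables on $\chi$ satisfy
\[
\Inf_O\le CT^{-1/4}\,\Pi,\qquad\sum_y\Inf_{Z_y}\le CT^{-1}\,\Pi,\qquad\sum_y\Inf_{S_y}\le CT^{d+1/2}\,\Pi .
\]
\end{lemma}

\begin{proof}
Let $q_y$ be the conditional probability of $A$ given all the noise except $\xi_y$. By Proposition \ref{prop:noise}(ii), a Cameron--Martin shift of $\xi_y$ of norm at most $\varepsilon$ lowers each $\varphi_x$ by at most $\varepsilon\kappa_y(x)$. Since $A$ is increasing, Gaussian isoperimetry gives
\[
P_\Lambda(\varphi+\varepsilon\kappa_y\in A)-P_\Lambda(\varphi\in A)\ge\EE\big[\Phi(\Phi^{-1}(q_y)+\varepsilon)-q_y\big].
\]
Divide by $\varepsilon$ and let $\varepsilon\downarrow0$. Fatou's lemma yields $\EE\,\mathcal I(q_y)\le\sum_x\kappa_y(x)\pi_x$. As $\sum_y\kappa_y(x)\le CT^{d+1/2}$, we obtain
\begin{equation}\label{eq:iso}
\sum_y\EE\,\mathcal I(q_y)\le CT^{d+1/2}\,\Pi .
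\end{equation}
Let $q_O$ be the conditional probability of $A$ given all the noise except $O$. The same argument, with Proposition \ref{prop:noise}(i) and the constant shift $CT^{-1/4}$, gives $\EE\,\mathcal I(q_O)\le CT^{-1/4}\Pi$.

Write $\bar q:=\min\{q,1-q\}$, so that $\bar q\le C\mathcal I(q)$. We have $\Inf_O\le2\EE\,\bar q_O$, which proves the first bound. If $S_y$ or $Z_y$ is resampled, the old and the new path $\xi_y$ each have the Wiener law. So, given the rest of the noise, $\chi$ changes with probability at most $2\bar q_y$. With \eqref{eq:iso} this proves the third bound.

When $Z_y$ is resampled, the path changes with probability at most $2\lambda$. Hence $\Inf_{Z_y}\le2\EE\min\{\bar q_y,\lambda\}$. Considering the cases $\bar q\le\lambda$ and $\bar q>\lambda$ separately, we find
\[
\min\{\bar q,\lambda\}\le\frac{C\,\mathcal I(q)}{\sqrt{\log(1/\lambda)}}\le\frac{C\sqrt T}{r}\,\mathcal I(q)=CT^{-d-3/2}\,\mathcal I(q).
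\]
With \eqref{eq:iso} this proves the second bound.
\end{proof}

For $x\in B_n$ and $1\le j\le n$, let $E_{x,j}$ be the event that $x\in\partial B_j$ or that some neighbor of $x$ is connected to $\partial B_j$ in $\{\varphi\ge h\}\cap B_n$. Put
\[
\eta^\Lambda(h):=\max_{x\in B_n}\frac1n\sum_{j=1}^nP_\Lambda(E_{x,j}).
\]

\begin{lemma}\label{lem:algorithm}
There are algorithms $\mathsf A_1,\dots,\mathsf A_n$, each determining $\chi$, such that for every $y\in\Lambda$,
\[
\frac1n\sum_{j=1}^n\PP(\mathsf A_j\text{ queries }S_y)\le CT^d\sqrt{\eta^\Lambda(h)} .
\]
\end{lemma}

\begin{proof}
Each algorithm begins by querying $O$ and all the $Z_y$. For $x\in B_n$ and an integer $\rho$, let $\varphi_x^\rho$ be the value of $\varphi_x$ obtained by replacing with $0$ every path $\xi_y$ that is not large and has $y\notin B_\rho(x)$. It is determined by $O$, the $Z_y$, and the $S_y$ with $y\in B_\rho(x)$. By Proposition \ref{prop:noise}(iii), there is an integer $\rho_0\le CT$ such that
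\[
|\varphi_x^\rho-\varphi_x|\le e^{-\rho/2}\qquad\text{for all }\rho\ge\rho_0 .
\]

To \emph{test} $x$, query the $S_y$ in $B_\rho(x)$ for $\rho=\rho_0,\rho_0+1,\dots$, and stop when $|\varphi_x^\rho-h|>e^{-\rho/2}$. Almost surely the test stops, and it then knows whether $\varphi_x\ge h$. It goes beyond a radius $\rho\ge\rho_0$ only if $|\varphi_x-h|\le2e^{-\rho/2}$. So by \eqref{eq:density}, a test of $x$ would query $S_y$ with probability at most
\[
\ell(x,y):=I_{\{|x-y|\le\rho_0\}}+Ce^{-|x-y|/2}.
\]

The algorithm $\mathsf A_j$ tests all sites of $\partial B_j$. It then repeatedly tests those sites of $B_n$ that are adjacent to a site already found to lie in $\{\varphi\ge h\}$. This determines $\chi$, because a path from $0$ to $\partial B_n$ meets $\partial B_j$. The site $x$ is tested only on $E_{x,j}$. Therefore the average in the statement is at most
\[
\sum_{x\in B_n}\min\{\eta^\Lambda(h),\ell(x,y)\}\le\sqrt{\eta^\Lambda(h)}\sum_{x\in\Z^d}\sqrt{\ell(x,y)}\le CT^d\sqrt{\eta^\Lambda(h)} .\qedhere
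\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:onearm}]
Apply the OSSS inequality to each $\mathsf A_j$ and average over $j$. Bound the query probabilities of $O$ and of the $Z_y$ by $1$. With $\eta=\eta^\Lambda(h)$, Lemmas \ref{lem:influence} and \ref{lem:algorithm} give
\[
\theta^\Lambda(1-\theta^\Lambda)\le C\big(T^{-1/4}+T^{2d+1/2}\sqrt\eta\big)\,\Pi .
\]
Choose $T:=\max\{2,\eta^{-1/(4d+2)}\}$, so that the bracket is at most $C\eta^\alpha$. For $h\ge0$ we have $\theta^\Lambda(h)\le P_\Lambda(\varphi_0\ge0)=1/2$. Hence
\[
-\frac{d}{dh}\log\theta^\Lambda(h)\ge c\,\eta^\Lambda(h)^{-\alpha},\qquad h\ge0 .
\]
Since $\eta^\Lambda$ is nonincreasing, integration gives $\theta^\Lambda(h+\varepsilon)\le\exp[-c\,\varepsilon\,\eta^\Lambda(h)^{-\alpha}]$.

Now let $\Lambda\uparrow\Z^d$. By \eqref{eq:density}, the probabilities of all the events involved converge. If $|x|=i$, translation invariance of $P$ gives $P(E_{x,j})\le2d\,\theta_{(|i-j|-1)^+}(h)$. So the limit of $\eta^\Lambda(h)$ is at most $6d\,\Sigma_n(h)/n$, and the proposition follows.
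\end{proof}

\section{Proof of the main results}\label{sec:pf}

We first integrate the inequality of Section \ref{sec:diff1}. This gives a crossing estimate at a positive level, although the boundary values are zero.

\begin{proposition}\label{prop:network}
Let $0<\delta\le\min\{1,1/(4\Gamma)\}$. Consider any network in which the vertices of $\Lambda$ have degree at most $\Delta$. With $P_\Lambda$-probability at least $1-e^{-2\delta^2C(X,Y)}$, there is a path from $X$ to $Y$ all of whose interior vertices lie in $\{\varphi\ge\delta\}$.
\end{proposition}

\begin{proof}
For $t\in[0,1]$, set $(p(t),h(t)):=(2\Gamma\delta t,\,-\delta+2\delta t)$. This segment lies in $[0,1/2]\times[-1,1]$. By Proposition \ref{prop:diff}, $\mu_{p(t),h(t)}(\cH)$ is nondecreasing in $t$.

At $t=0$, the couplings \eqref{eq:Je} are at least those of Proposition \ref{prop:critical}. Indeed they agree on edges inside $\Lambda$, and $J(\delta,s)\le2Ls$ on edges at a terminal. So $\mu_{0,-\delta}(\cH)\ge1-e^{-2\delta^2C(X,Y)}$. At $t=1$, every vertex of $\Lambda$ on an open path has $\varphi>\delta$.
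\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:signs}]
Let $\delta:=\min\{1/(4\Gamma),\,1/(4\sqrt{\Delta L})\}$. Let $\Lambda\subset V$ be finite and contain $o$ and its neighbors. Conditionally on $\varphi_o=0$, the measure $P_\Lambda$ is the law of the field on the network with free vertices $\Lambda\setminus\{o\}$, with $X=\{o\}$, and with $Y$ the outer vertex boundary of $\Lambda$. Here $C(X,Y)\ge\capa(o)$.

The event in Proposition \ref{prop:network} is increasing. By Proposition \ref{prop:basic}(iii), its conditional probability given $\varphi_o=s$ is therefore at least $1-e^{-2\delta^2\capa(o)}$ for every $s\ge0$. By symmetry and \eqref{eq:density}, $P_\Lambda(\varphi_o\ge\delta)\ge1/4$.

It follows that for each $n$ and all large enough $\Lambda$, the set $\{\varphi\ge\delta\}$ connects $o$ to a vertex at graph distance $n$ with $P_\Lambda$-probability at least $\frac14(1-e^{-2\delta^2\capa(o)})$. This event is closed and depends on finitely many coordinates, so the same bound holds under $P$. Let $n\to\infty$. The statement for $\{\varphi\le-\delta\}$ follows by symmetry.
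\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Theorem \ref{thm:signs} gives $h_*\ge\delta>0$. If $|h|<h_*$, then by ergodicity and symmetry both $\{\varphi\ge h\}$ and $\{\varphi\le h\}$ contain an infinite cluster almost surely. Given the field outside a finite set, the field inside it has a positive density. So each of these clusters is unique by the theorem of Burton and Keane \cite{BK89}. This proves (i).

We next show that a small one-arm probability at one scale forces fast decay at a slightly higher level. Suppose that $h\ge0$ and $\theta_m(h)\le a$, where $1/a$ is an integer. Then
\begin{equation}\label{eq:sigma}
\Sigma_n(h)/n\le m/n+a\le2a\qquad\text{for all }n\ge m/a .
\end{equation}
If $a$ is below a constant $a_*=a_*(d,L)\le1/2$, Proposition \ref{prop:onearm} gives
\[
\theta_{m/a}(h+a^{\alpha/2})\le\exp\big[-c_02^{-\alpha}a^{-\alpha/2}\big]\le a^3 .
\]

Start from $h_0\ge0$, $m_0\ge1$ and $a_0\le a_*$ with $1/a_0$ an integer and $\theta_{m_0}(h_0)\le a_0$. Define
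\[
a_{j+1}:=a_j^3,\qquad m_{j+1}:=m_j/a_j,\qquad h_{j+1}:=h_j+a_j^{\alpha/2}.
\]
By induction, $\theta_{m_j}(h_j)\le a_j$ and $m_j\le m_0a_j^{-1/2}$. The levels $h_j$ increase to a limit $h_\infty\le h_0+Ca_0^{\alpha/2}$. If $m_{j+1}\le n<m_{j+2}$, then $n\le m_0a_j^{-9/2}$, and \eqref{eq:sigma} gives
\[
\Sigma_n(h_\infty)/n\le2a_j\le2(m_0/n)^{2/9}.
\]
Applying Proposition \ref{prop:onearm} once more, we find for every $h>h_\infty$ a constant $c>0$ such that
\begin{equation}\label{eq:decay}
\theta_n(h)\le\exp(-cn^{2\alpha/9})\qquad\text{for all }n\ge m_1 .
\end{equation}
Since $\theta_n(h)\le1/2$, we may decrease $c$ so that \eqref{eq:decay} holds for all $n\ge1$.

We have $\theta_1(h_0)\le P(\varphi_0\ge h_0)$, which tends to $0$ as $h_0\to\infty$. So the iteration can be started with $m_0=1$ and $h_0$ large, and hence $h_*<\infty$.

Finally, let $h>h_*$ and choose $h_0\in(h_*,h)$. Choose $a_0$ so small that $h_\infty<h$. Since $\theta_m(h_0)\to0$, there is $m_0$ with $\theta_{m_0}(h_0)\le a_0$. Then \eqref{eq:decay} proves (ii), with $\gamma=2\alpha/9$.
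\end{proof}

\appendix
\section{The infinite-volume limit}

We prove the facts about $P$ on $\Z^d$ that were stated in the introduction. The argument is a version of the coupling of Funaki and Spohn \cite{FS97}, included to keep the paper self-contained.

\begin{proposition}\label{prop:limit}
Let $d\ge3$. As $\Lambda\uparrow\Z^d$, each $\varphi_x^\Lambda(0)$ converges in $L^2$ to a limit that does not depend on the exhaustion. The law $P$ of the limiting field is translation invariant and ergodic.
\end{proposition}

\begin{proof}
Take two exhaustions $(\Lambda_j)$ and $(\Lambda_j')$, and let $u:=\varphi^{\Lambda_j}-\varphi^{\Lambda'_j}$. It suffices to show that $\EE u_x^2\to0$ for every $x$. The process $u$ is stationary in time and solves $\partial_tu=\cL_tu$ in $\Lambda_j\cap\Lambda_j'$, with coefficients as in \eqref{eq:linear}.

For an integer $r\ge1$, let $\zeta$ be a $(1/r)$-Lipschitz cutoff that equals $1$ on $B_r$ and vanishes for $|x|\ge2r$. For large $j$, stationarity of $\EE\sum_x\zeta_x^2u_x^2$ gives
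\[
0=\EE\sum_{xy}c_{xy}(u_x-u_y)(\zeta_x^2u_x-\zeta_y^2u_y)=\EE\sum_{xy}c_{xy}\big[(\zeta_xu_x-\zeta_yu_y)^2-u_xu_y(\zeta_x-\zeta_y)^2\big].
\]
Hence
\begin{equation}\label{eq:cacc}
\EE\sum_{xy}(\zeta_xu_x-\zeta_yu_y)^2\le CF(r),\qquad F(r):=r^{-2}\sum_{r\le|x|\le2r}\EE u_x^2 .
\end{equation}
By the Brascamp--Lieb inequality, the average of $u$ over a cube of side $\ell$ has second moment at most $C\ell^{2-d}$. In particular $F(r)\le Cr^{d-2}$. Pass to a subsequence along which all covariances $\EE u_xu_y$ converge, and let $u$ now denote a centered field with the limiting covariance. It satisfies the above bounds for all $r$ and $\ell$, and we must show that $u=0$.

Let $\varepsilon\le1/2$ and $r\ge1/\varepsilon$. Cover $B_{2r}$ by disjoint cubes of side $\lceil\varepsilon r\rceil$ inside $B_{3r}$, and apply the Poincar\'e inequality in each cube. Using \eqref{eq:cacc} at scale $3r$, we get
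\[
F(r)\le C\varepsilon^2F(3r)+C\varepsilon^{2-d}.
\]
Fix $\varepsilon$ with $C\varepsilon^2\le3^{-d}$. Since $F(r)\le Cr^{d-2}$, iteration shows that $F$ is bounded. Hardy's inequality on $\Z^d$, applied to $\zeta u$, and \eqref{eq:cacc} give
\[
\sum_{|x|\le r}\frac{\EE u_x^2}{(1+|x|)^2}\le CF(r).
\]
So the full series converges, which forces $F(r)\to0$. The same inequality then gives $u=0$.

The limit does not depend on the exhaustion, so it is a translation equivariant function of the independent, identically distributed paths $(\beta_x)_{x\in\Z^d}$. Its law is therefore translation invariant and ergodic.
\end{proof}

\end{document}
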